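\documentclass[11pt]{amsart}
\usepackage[cm]{fullpage}
\usepackage{amssymb,amsmath,amsthm}

\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{corollary}{Corollary}[section]

\newcommand{\al}{\alpha}
\newcommand{\ve}{\varepsilon}
\newcommand{\ov}[1]{\overline{#1}}
\newcommand{\jp}[1]{\langle #1\rangle}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\Lim}{\operatorname{\overline{Lim}}}

\begin{document}

\title{Uniqueness for mean field equations \\ and metrics of constant $Q$-curvature}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the mean field equation with logarithmic kernel on $\R^n$, for a potential which is either even and uniformly convex or a nonnegative quadratic form. We determine when a solution exists and prove that it is unique up to translation. This completes the classification of conformal metrics on $\R^3$ and $\R^4$ with finite volume and constant positive $Q$-curvature.
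\end{abstract}

\maketitle

\section{Introduction}

Solutions of the Liouville equation
\begin{equation}\label{liouville}
(-\Delta)^{n/2}u=(n-1)!\,e^{nu}\quad\textrm{on }\R^n,\qquad \omega:=\int e^{nu}<\infty,
\end{equation}
correspond to conformal metrics $e^{2u}|dx|^2$ of volume $\omega$ with the $Q$-curvature of the unit sphere. Chen-Li \cite{CL} showed that for $n=2$ all solutions are \emph{spherical}, meaning that $e^u=2\lambda/(1+\lambda^2|x-x_0|^2)$. In higher dimensions, the work of Lin \cite{L} for $n=4$, Martinazzi \cite{M} for even $n$, Jin-Maalaoui-Martinazzi-Xiong \cite{JMMX} for $n=3$ and Hyder \cite{H2} for odd $n$ shows that every solution is smooth and satisfies
\begin{equation}\label{rep}
u(x)=\frac{2}{|S^n|}\int\log\frac{1+|y|}{|x-y|}\,e^{nu(y)}dy-P(x).
\end{equation}
Here $P$ is a polynomial of degree at most $n-1$ which is bounded below, and $u$ is spherical exactly when $P$ is constant (see also \cite{WX}). For odd $n$ we understand (\ref{liouville}) in the sense of \cite{JMMX,H2}.

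Non-spherical solutions were found by Chang-Chen \cite{ChC}. Wei-Ye \cite{WY} proved that for $n=4$ every positive definite quadratic $P$ occurs with every volume $\omega<|S^4|$, and this was extended to other dimensions in \cite{HM,H1}. To turn (\ref{rep}) into a classification one needs to know whether $P$ and $\omega$ determine $u$, and also which volumes occur when $P$ is degenerate. As far as we know, both questions have remained open.

The first is a uniqueness problem for a mean field equation with a log-concave weight. One approach to such problems in the plane is through Bol's isoperimetric inequality \cite{S,BaL}, but it requires the logarithm of the weight to be subharmonic, which is the opposite of our situation. Uniqueness is also known in one-dimensional and radial settings: see Ahrend-Lenzmann \cite{AL} and Calvez-Carrillo \cite{CC} for $n=1$, and \cite{BKLN} for $n=2$ with an isotropic Gaussian weight.

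Our approach needs no radial symmetry. Up to an infinite constant, $-\log|x|^2$ is the integral of the Gaussians $\exp(-e^\sigma|x|^2)$ over $\sigma\in\R$. We use this to compare a given solution with a system of particles joined by springs of stiffness $e^{\sigma}$ along the edges of a random graph. In the variables $\sigma$ this system is log-concave, and it follows that every solution is a global minimizer of the free energy. A quantitative form of the log-concavity then gives uniqueness.

The log-concavity comes from the inequality with which Cordero-Erausquin, Fradelizi and Maurey \cite{CFM} proved the (B) conjecture. That inequality was applied to Gaussian mixtures in \cite{ENT}, and convexity in logarithmic spring constants was exploited by Brydges-Spencer \cite{BS}. Our random graph is a planted ensemble in the sense of \cite{AC}. Particle approximations of mean field equations go back to \cite{CLMP,K}, and the use of convexity to prove uniqueness of gradient Gibbs states to Funaki-Spohn \cite{FS}.

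The setting is as follows. Let $n\ge2$ and let $V\in C^2(\R^n)$ be an even function with $V(0)=0$, of one of two types:
\begin{enumerate}
\item[(A)] $C^{-1}\,\mathrm{Id}\le D^2V\le C(1+|x|)^{C}\,\mathrm{Id}$ for some $C>0$;
\item[(B)] $V(x)=x\cdot Ax$ for a nonzero symmetric matrix $A\ge0$.
\end{enumerate}
We write $\ell$ for the dimension of the subspace $\{V=0\}$, so that $\ell=0$ in case (A). Given $\beta>0$, a \emph{solution} of the mean field equation is a positive continuous probability density $\rho$ on $\R^n$ such that, for some constant $c$,
\begin{equation}\label{mf}
\log\rho=c-V+\beta\Phi_\rho,\qquad\textrm{where }\ \Phi_\rho(x)=\int\log\frac{1+|y|}{|x-y|}\,\rho(y)\,dy.
\end{equation}
The associated free energy is
$$\cF(\eta)=\int\eta(\log\eta+V)+\frac{\beta}{2}\iint\log|x-y|\,\eta(x)\eta(y)\,dx\,dy,$$
which is finite on the set $\cA$ of bounded probability densities with $\int(V+\log(1+|x|))\eta<\infty$.

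\begin{theorem}\label{mainthm}
Equation (\ref{mf}) has a solution if and only if $2\ell<\beta<2n$. In this range there is exactly one even solution, it minimizes $\cF$ on $\cA$, and the solutions are precisely its translates by vectors in $\{V=0\}$.
\end{theorem}

When $n=2$, equation (\ref{mf}) describes the equilibria of mass $2\pi\beta$ of the Keller-Segel system in the potential $V$, and $\beta<4$ is the whole subcritical range. In dimensions three and four we obtain all solutions of (\ref{liouville}):

\begin{corollary}\label{cor}
Let $n=3$ or $4$. Every non-spherical solution of (\ref{liouville}) satisfies
\begin{equation}\label{asym}
u(x)=-x\cdot Ax+O(|x|),\quad\textrm{as }|x|\to\infty,
\end{equation}
for a nonzero symmetric matrix $A\ge0$. Given such an $A$, a solution of volume $\omega$ satisfying (\ref{asym}) exists if and only if
$$\Big(1-\frac{\operatorname{rank}A}{n}\Big)|S^n|<\omega<|S^n|,$$
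and it is unique up to translation.
\end{corollary}

To see this, note that a polynomial of degree at most three which is bounded below has the form $(x-x_0)\cdot A(x-x_0)+c$ with $A\ge0$. After a translation we have $x_0=0$, and then (\ref{rep}) says that $\rho=e^{nu}/\omega$ solves (\ref{mf}) with $V=n\,x\cdot Ax$ and $\beta=2n\omega/|S^n|$. Conversely, a solution of (\ref{mf}) with these data gives a solution of (\ref{rep}), and hence of (\ref{liouville}) by the formula for the fundamental solution of $(-\Delta)^{n/2}$. The asymptotics (\ref{asym}) follow from (\ref{phibound}) and Lemma \ref{decay} below.

For $n\ge5$ the same argument shows that $P$ and $\omega$ determine $u$ up to translation whenever $P$ is quadratic, or even and uniformly convex. We make no claim about other polynomials.

The paper is organized as follows. Section \ref{sectionprelim} contains decay estimates, the existence part of Theorem \ref{mainthm}, and some inequalities for log-concave measures. In Section \ref{section3} we consider springs on an arbitrary finite graph and prove that the logarithm $\Psi(\sigma)$ of the partition function is concave, with a remainder which is independent of the graph.

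In Section \ref{section4} we build a random graph from a solution $\rho$. We show that $\cF(\eta)-\cF(\rho)$ bounds a relative entropy from above, and so is nonnegative. In Section \ref{section5} we use the remainder to show that all minimizers produce the same statistics of springs at a vertex. These statistics determine the minimizer up to translation.

\section{Preliminaries}\label{sectionprelim}

We write $\jp{x}=1+|x|$. After a rotation, $x=(x',x'')\in\R^{n-\ell}\times\R^\ell$ with $\{V=0\}=\{x'=0\}$, and $A$ is diagonal in case (B). In both cases $V$ is independent of $x''$, and there is $a>0$ such that $V-a|x'|^2$ is convex and nonnegative. Terms involving $x''$ are absent if $\ell=0$.

\subsection{Decay of solutions}
For a probability density $\eta$ put $w_\eta(x)=\int\log^+(1/|x-y|)\,\eta(y)dy$. Since $|x-y|\le\jp{x}\jp{y}$ and $\jp{y}\le2\jp{x}\max(1,|x-y|)$, we have
\begin{equation}\label{phibound}
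-\log\jp{x}\le\Phi_\eta(x)\le w_\eta(x)+\log(2\jp{x}).
\end{equation}

\begin{lemma}\label{decay}
Let $\rho$ be a solution of (\ref{mf}). Then $\beta>\ell$, and $\rho\le C_b\jp{x}^{-b}e^{-V}$ for every $b<\beta$. In particular $\rho\in\cA$, and there are $\ve\in(0,1)$ and $C$ with
\begin{equation}\label{moment}
\int\jp{x}^{2\ve}\rho<\infty,\qquad\int\frac{\rho(y)}{|x-y|}\,dy\le\frac{C}{\jp{x}}.
\end{equation}
\end{lemma}
\begin{proof}
By (\ref{phibound}), $\rho\ge e^c\jp{x}^{-\beta}e^{-V}$, and integrability forces $\beta>\ell$. The function $\log\jp{y}-\log^+|x-y|$ is at most $\log(2\jp{x})$ for all $y$, and at most $C_r-\log\jp{x}$ for $|y|\le r$. Taking $r$ large gives
$$\rho\le C_b\jp{x}^{-b}e^{-V+\beta w_\rho},\qquad 0\le b<\beta,$$
so we need to bound $w_\rho$. If $|x_0|$ is large, the mass $m$ of $\rho$ in $B_2(x_0)$ satisfies $2\beta m\le1$. For $x\in B_1(x_0)$, Jensen's inequality gives
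$$e^{2\beta w_\rho(x)}\le\frac1m\int_{B_2(x_0)}\max(1,|x-y|^{-1})\rho(y)\,dy.$$
Integrating in $x$, we see that $\|\rho\|_{L^2(B_1(x_0))}\le C$, and hence $w_\rho(x_0)\le C$. On compact sets $w_\rho$ is bounded because $\rho$ is continuous.

Now fix $b\in(\ell,\beta)$. The first part of (\ref{moment}) holds if $2\ve<b-\ell$. For the second it suffices to consider the region $|x-y|\le\jp{x}/2$, where $\rho(y)\le C\jp{x}^{-b}e^{-a|y'|^2}$. If $\ell=0$ its contribution is exponentially small. If $\ell\ge1$, then $\int_{B_r(x)}e^{-a|y'|^2}dy\le C\min(r^n,r^\ell)$, and a dyadic decomposition bounds the contribution by $C\jp{x}^{\ell-1-b}\log(2\jp{x})$.
\end{proof}

We will also use the elementary inequality
\begin{equation}\label{negent}
\eta\log^+(1/\eta)\le\eta\log(1/g)+g,\qquad\textrm{for }0<g\le1.
\end{equation}
With $g=\jp{x}^{-n-1}$ it shows that $\eta\log\eta$ is integrable for $\eta\in\cA$. By dominated convergence, the \emph{truncations} $\eta^r=\eta1_{B_r}/\int_{B_r}\eta$ of any $\eta\in\cA$ satisfy $\cF(\eta^r)\to\cF(\eta)$ as $r\to\infty$.

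\subsection{Existence}
Existence follows from the direct method. We give the argument since it yields the sharp range of $\beta$ when $\ell>0$.

\begin{proposition}\label{exist}
If $2\ell<\beta<2n$ then (\ref{mf}) has a solution.
\end{proposition}
\begin{proof}
Let $\mathcal{C}$ be the convex set of probability densities $\eta$ which are radially nonincreasing in $x''$ and have $\int\eta(\log^+\eta+V+|x|^2)<\infty$. Fix $\ell<b'<\beta/2<b<n$. The inequality $st\le s\log^+s+e^t$ gives
\begin{equation}\label{young}
b\,w_\eta(x)\le\int\eta\log^+\eta+C,\quad\textrm{for all }x.
\end{equation}
The $x''$-marginal of $\eta\in\mathcal{C}$ is a mixture of uniform measures on centered balls. The average of $\log^+|x''-y''|$ over $x''\in B_r$ is at least $\log^+r-C$ for every $y''$, and so
$$\iint\log^+|x-y|\,\eta(x)\eta(y)\,dx\,dy\ge\int\eta\log\jp{x''}-C.$$
Combining these with (\ref{negent}) for $g=\jp{x''}^{-b'}e^{-V/2}$, we obtain on $\mathcal{C}$
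\begin{equation}\label{coercive}
\cF(\eta)\ge\Big(1-\frac{\beta}{2b}\Big)\int\eta\log^+\eta+\frac12\int V\eta+\Big(\frac\beta2-b'\Big)\int\eta\log\jp{x''}-C.
\end{equation}

For $0<t\le1$ we minimize $\cF_t(\eta)=\cF(\eta)+t\int|x|^2\eta$ on $\mathcal{C}$. By (\ref{coercive}), a minimizing sequence has a subsequence converging weakly in $L^1$ to an element of $\mathcal{C}$. Along the sequence, (\ref{young}) gives for $M>1>r$,
$$\iint_{|x-y|<r}\log\frac1{|x-y|}\,\eta(x)\eta(y)\,dx\,dy\le C\int_{\{\eta>M\}}\eta+M\int_{B_r}\log\frac1{|x|}\,dx,$$
which can be made uniformly small. Hence the part of the interaction coming from $\log^+(1/|x-y|)$ converges. The remaining part and $\int\eta(\log\eta+V+t|x|^2)$ are weakly lower semicontinuous, so there is a minimizer $\eta_t$.

Let $\hat\eta$ be the probability density proportional to $\exp(\beta\Phi_{\eta_t}-V-t|x|^2)$. It lies in $\mathcal{C}$, by (\ref{phibound}), (\ref{young}) and the fact that a convolution of radially nonincreasing functions is radially nonincreasing. Convexity of $\eta\log\eta$ gives
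$$\cF_t((1-s)\eta_t+s\hat\eta)\le\cF_t(\eta_t)-s\int\eta_t\log(\eta_t/\hat\eta)+O(s^2).$$
It follows that $\eta_t=\hat\eta$, that is, $\log\eta_t=c_t-V-t|x|^2+\beta\Phi_{\eta_t}$.

Since $\cF(\eta_t)$ is bounded above, (\ref{coercive}) shows that $\eta_t$ converges weakly in $L^1$ to a probability density $\rho$ along a sequence $t\to0$, and that $\Phi_{\eta_t}$ is locally uniformly bounded. Integrating $\eta_t$ over a large ball shows that $c_t$ is bounded. Thus the $\eta_t$ are locally uniformly bounded and $\Phi_{\eta_t}\to\Phi_\rho$ pointwise. Then $\Phi_\rho$ is continuous and $\rho$ solves (\ref{mf}).
\end{proof}

\subsection{Log-concave measures}
For probability measures $\mu,\nu$, write $H(\mu|\nu)=\int\log(d\mu/d\nu)\,d\mu\ge0$ for the relative entropy. It does not increase on passing to marginals, and
\begin{equation}\label{dv}
\int F\,d\mu\le H(\mu|\nu)+\log\int e^F\,d\nu.
\end{equation}

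Let $\nu$ be a probability measure on $\R^d$ with density proportional to $e^{-U}$. Assume that $U\in C^2$ is even and that $U-P$ is convex for a positive definite quadratic form $P$. Then every even polynomial $g$ satisfies
\begin{equation}\label{cfm}
\Var_\nu(g)\le\int\sup_{\xi\in\R^d}\big(\nabla g(x)\cdot\xi-P(\xi)\big)\,d\nu(x).
\end{equation}
For $P=|x|^2/2$ this is the inequality $\Var_\nu(g)\le\frac12\int|\nabla g|^2d\nu$ of \cite{CFM}, valid whenever $\int\nabla g\,d\nu=0$. The general case follows by a linear change of variables. If $P\ge\kappa|x|^2$, then the Bakry-\'Emery and Herbst inequalities \cite[Chapter 5]{BGL} state that
\begin{equation}\label{be}
H(\mu|\nu)\le\frac1{4\kappa}\int\Big|\nabla\log\frac{d\mu}{d\nu}\Big|^2d\mu,\qquad
\log\int e^{F}d\nu\le\int F\,d\nu+\frac{\operatorname{Lip}(F)^2}{4\kappa}.
\end{equation}

The last lemma concerns measures on a cube. Its first part is proved by the method of Bobkov-Ledoux \cite{BoL}.

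\begin{lemma}\label{cube}
Let $I$ be a compact interval, $\Psi$ a continuous concave function on $I^m$, and $\nu$ the probability measure on $I^m$ with density proportional to $e^\Psi$.
\begin{enumerate}
\item[(i)] If $\mu=e^g\nu$ is a probability measure with $g\in C^1(I^m)$, then $H(\mu|\nu)\le|I|\int\sum_\al|\partial_\al g|\,d\mu$.
\item[(ii)] Any two probability measures $\mu_0,\mu_1$ on $I^m$ have a coupling $\pi$ with
$$\int\Big(\Psi\Big(\frac{\sigma+\tau}2\Big)-\frac{\Psi(\sigma)+\Psi(\tau)}2\Big)d\pi(\sigma,\tau)\le\frac{H(\mu_0|\nu)+H(\mu_1|\nu)}2.$$
\end{enumerate}
\end{lemma}
\begin{proof}
For (i), let $g_t(\tau)$ be the maximum of $g(\sigma)$ over those $\sigma\in I^m$ with $\max_\al|\sigma_\al-\tau_\al|\le t|I|$. The Pr\'ekopa-Leindler inequality gives
$$\int e^{g_t}d\nu\ge\Big(\int e^{g/(1-t)}d\nu\Big)^{1-t}=1+tH(\mu|\nu)+o(t).$$
On the other hand $g_t\le g+t|I|\sum_\al|\partial_\al g|+o(t)$ uniformly. Now let $t\to0$.

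For (ii) we may assume that the right hand side is finite. Let $\pi$ be the optimal coupling for the quadratic cost, and $\mu_{1/2}$ the law of $(\sigma+\tau)/2$. By McCann's theorem \cite{Mc}, the integral $\int p\log p$ for the density $p$ of $\mu_{1/2}$ is at most the average of the corresponding integrals for $\mu_0$ and $\mu_1$. The claim then follows from $H(\mu_{1/2}|\nu)\ge0$.
\end{proof}

\section{A concavity inequality}\label{section3}

Let $\cQ$ be the set of quadratic forms $q$ on $\R^n$ with $\frac12|x|^2\le q(x)\le2|x|^2$, equipped with normalized Lebesgue measure $dq$. By a \emph{graph} $G$ on $\{1,\ldots,N\}$ we mean a finite list of edges $\al=1,\ldots,m$, each consisting of two vertices $i_\al<j_\al$ and a label $q_\al\in\cQ$. Multiple edges are allowed. The labels will be used in Section \ref{section5} to detect directions.

Fix $L\ge2$ and set
$$\delta=e^{-L},\qquad I=[-L,2L].$$
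For $x=(x_1,\ldots,x_N)\in(\R^n)^N$ and $\sigma\in\R^m$, write $\Delta_\al x=x_{i_\al}-x_{j_\al}$ and define
$$Q_\al(x)=e^{\sigma_\al}q_\al(\Delta_\al x),\qquad U_\sigma(x)=\sum_\al Q_\al(x)+\sum_i\big(V(x_i)+\delta|x_i|^2\big),\qquad\Psi(\sigma)=\log\int e^{-U_\sigma}dx.$$
Let $\nu_\sigma=e^{-U_\sigma-\Psi(\sigma)}dx$, and let $D_i=D_i(\sigma)=\sum_{\al\ni i}e^{\sigma_\al}$, where the sum is over the edges at $i$. The main result of this section is the following.

\begin{lemma}\label{concave}
There is a constant $c>0$, depending only on $n$ and $V$, such that for all $\sigma,\theta\in\R^m$,
\begin{equation}\label{key}
-D^2\Psi(\theta,\theta)=\sum_\al\theta_\al^2\int Q_\al\,d\nu_\sigma-\Var_{\nu_\sigma}\Big(\sum_\al\theta_\al Q_\al\Big)\ge c\sum_\al\frac{e^{\sigma_\al}\theta_\al^2}{(1+D_{i_\al}+D_{j_\al})^2}.
\end{equation}
Moreover,
\begin{equation}\label{virial}
\sum_\al\int Q_\al\,d\nu_\sigma\le\frac{nN}2.
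\end{equation}
\end{lemma}
\begin{proof}
Integration by parts gives $\int x\cdot\nabla U_\sigma\,d\nu_\sigma=nN$, and (\ref{virial}) follows since $y\cdot\nabla V(y)\ge0$. The equality in (\ref{key}) is obtained by differentiating $\Psi$ twice.

Apply (\ref{cfm}) with $g=\sum\theta_\al Q_\al$ and $P=\sum_\al Q_\al+\sum_i(a|x_i'|^2+\delta|x_i|^2)$. Completing the square,
$$\nabla g(x)\cdot\xi-P(\xi)\le\sum_\al\theta_\al^2Q_\al(x)-\sum_\al Q_\al(\theta_\al x-\xi)-a\sum_i|\xi_i'|^2.$$
Let $t_i$ and $z_\al$ be the first coordinates of $\xi_i$ and $\Delta_\al x$. We distribute each term $at_i^2$ among the edges at $i$, in proportion to $e^{\sigma_\al}$. Writing $i=i_\al$ and $j=j_\al$ in the sums, the Cauchy-Schwarz inequality gives
\[
\begin{split}
\sum_\al Q_\al(\theta_\al x-\xi)+a\sum_k|\xi_k'|^2\ge{}&\sum_\al e^{\sigma_\al}\Big(\frac12(\theta_\al z_\al-t_i+t_j)^2+\frac{at_i^2}{D_i}+\frac{at_j^2}{D_j}\Big)\\
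\ge{}&\sum_\al\frac{e^{\sigma_\al}\theta_\al^2z_\al^2}{2+(D_i+D_j)/a}.
\end{split}
\]
It remains to show that $\int z_\al^2\,d\nu_\sigma\ge c/(1+D_i)$. Let $\partial$ denote the derivative in the first coordinate of $x_i$. Integrating by parts, $\int z_\al\,\partial U_\sigma\,d\nu_\sigma=1$ and
$$\int(\partial U_\sigma)^2d\nu_\sigma=\int\partial^2U_\sigma\,d\nu_\sigma\le4D_i+2+\int|D^2V(x_i)|\,d\nu_\sigma.$$
In case (B) the last integrand is constant. In case (A) we may take $\kappa=a$ in (\ref{be}). Since $\nu_\sigma$ is even, every moment of $x_i$ is then bounded in terms of $n$ and $a$, and so the last integral is bounded in terms of $n$ and $V$. The required lower bound follows from the Cauchy-Schwarz inequality.
\end{proof}

Let $\nu_G$ be the probability measure on $(\R^n)^N\times I^m$ with density proportional to $e^{-U_\sigma(x)}$. A bar will denote the marginal in $\sigma$. Thus $\ov{\nu}_G$ has density proportional to $e^\Psi$, and Lemma \ref{cube} applies to it.

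We need two consequences of Lemma \ref{concave}. The first is a two-scale estimate in the spirit of \cite{GOVW}. It says that a measure which is nearly stationary for the system is close to $\nu_G$.

\begin{lemma}\label{lsi}
Let $f=f(x)$ be a positive $C^1$ function with $\nabla\log f$ bounded, and let $\mu$ be the probability measure proportional to $f\nu_G$. Then
$$H(\mu|\nu_G)\le\frac{L^3}{\delta}\int|\nabla\log f|^2d\mu+\frac{3nN}{L}.$$
\end{lemma}
\begin{proof}
Given $\sigma$, the conditional law $\mu_\sigma$ of $x$ is proportional to $f\nu_\sigma$. Put $h(\sigma)=H(\mu_\sigma|\nu_\sigma)$. By the chain rule for entropy and (\ref{be}),
\begin{equation}\label{chain}
H(\mu|\nu_G)=\int h\,d\ov{\mu}+H(\ov{\mu}|\ov{\nu}_G),\qquad\int h\,d\ov{\mu}\le\frac1{4\delta}\int|\nabla\log f|^2d\mu.
\end{equation}
We have $\ov{\mu}=e^g\ov{\nu}_G$, where $g(\sigma)=\log\int f\,d\nu_\sigma+\textrm{const}$, and so
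$$\partial_\al g=\int Q_\al\,d\nu_\sigma-\int Q_\al\,d\mu_\sigma.$$
Fix $\sigma$, and choose signs $s_\al=\pm1$ so that $F=\sum s_\al Q_\al$ satisfies $\int F\,d\mu_\sigma-\int F\,d\nu_\sigma=\sum|\partial_\al g|$.

For $0\le t\le1/2$, the probability measure proportional to $e^{tF}\nu_\sigma$ is $\nu_\tau$, where $e^{\tau_\al}=(1-ts_\al)e^{\sigma_\al}$. Applying (\ref{key}) and (\ref{virial}) at $\tau$ with $\theta_\al=s_\al/(1-ts_\al)$, we find that $\Var_{\nu_\tau}(F)\le2nN$. This variance is the second derivative in $t$ of $\log\int e^{tF}d\nu_\sigma$. Hence
$$\log\int e^{tF}d\nu_\sigma\le t\int F\,d\nu_\sigma+nNt^2.$$
Taking $t=L^{-2}$ and using (\ref{dv}) gives $\sum|\partial_\al g|\le L^2h+nNL^{-2}$. By Lemma \ref{cube}(i),
$$H(\ov{\mu}|\ov{\nu}_G)\le3L^3\int h\,d\ov{\mu}+\frac{3nN}{L},$$
and the lemma follows from (\ref{chain}).
\end{proof}

The second consequence uses the right hand side of (\ref{key}). Let $\chi\ge0$ be a Lipschitz function on $\R\times\cQ$, supported in $[0,1]\times\cQ$. Let $n_i(\sigma)$ be the number of edges at $i$ with $\sigma_\al\ge0$. For $0<\kappa\le1\le M$ define
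$$S(\sigma)=\sum_i\exp\Big(-\sum_{\al\ni i}\chi(\sigma_\al,q_\al)\Big),\qquad T(\sigma)=\sum_i\Big(\kappa\,n_i(\sigma)^2+\kappa^{-1}1_{\{D_i(\sigma)>M\}}\Big).$$

\begin{lemma}\label{stab}
For any probability measures $\mu_0,\mu_1$ on $I^m$,
$$\Big|\int S\,d\mu_0-\int S\,d\mu_1\Big|\le C\sum_{j=0,1}\Big(\int T\,d\mu_j+\frac{M^2}{\kappa}H(\mu_j|\ov{\nu}_G)\Big),$$
where $C$ depends only on $n$, $V$ and $\chi$.
\end{lemma}
\begin{proof}
Let $\sigma,\tau\in I^m$ and $\theta=\tau-\sigma$. Call an edge \emph{active} if $\max(\sigma_\al,\tau_\al)\ge0$. Call it \emph{good} if it is active and both of its endpoints $i$ have $D_i(\sigma),D_i(\tau)\le M$. We have
$$\Gamma(\sigma,\tau):=\Psi\Big(\frac{\sigma+\tau}2\Big)-\frac{\Psi(\sigma)+\Psi(\tau)}2=-\frac12\int_0^1\min(t,1-t)\,D^2\Psi|_{\sigma+t\theta}(\theta,\theta)\,dt.$$
Since $D_i$ is convex, it is at most $M$ along the whole segment if $i$ is an endpoint of a good edge $\al$. Also $\sigma_\al+t\theta_\al\ge-1$ on an interval of length $\min(1/2,1/|\theta_\al|)$ at one end of $[0,1]$. Therefore (\ref{key}) gives
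\begin{equation}\label{gain}
\Gamma(\sigma,\tau)\ge\frac{c}{M^2}\sum_{\al\textrm{ good}}\min(1,\theta_\al^2).
\end{equation}

On the other hand $|S(\sigma)-S(\tau)|\le C\sum_{\al\textrm{ active}}\min(1,|\theta_\al|)$. The number of active edges which are not good is at most
$$\sum_i\big(n_i(\sigma)+n_i(\tau)\big)\big(1_{\{D_i(\sigma)>M\}}+1_{\{D_i(\tau)>M\}}\big)\le2\big(T(\sigma)+T(\tau)\big).$$
For the good edges we use $\min(1,|\theta_\al|)\le\kappa+\kappa^{-1}\min(1,\theta_\al^2)$, and note that $\kappa$ times their number is at most $T(\sigma)+T(\tau)$. With (\ref{gain}) this gives
$$|S(\sigma)-S(\tau)|\le C\Big(T(\sigma)+T(\tau)+\frac{M^2}\kappa\Gamma(\sigma,\tau)\Big).$$
Now integrate against the coupling of Lemma \ref{cube}(ii).
\end{proof}

\section{An entropy estimate}\label{section4}

In this section we fix a solution $\rho$ of (\ref{mf}). Constants may depend on $\rho$, but not on $N$, and not on $L$ unless written $C_L$. We use the notation
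$$\Lim=\limsup_{L\to\infty}\,\limsup_{N\to\infty}.$$

Integrating out the stiffness of one spring produces the kernels
$$k_q(x)=\int_I\exp(-e^\sigma q(x))\,d\sigma,\qquad K(x)=\int_{\cQ}k_q(x)\,dq.$$
Clearly $0<k_q\le3L$, and on any bounded set $k_q\ge L/2$ once $L$ is large. Comparing the integrand with the indicator function of $\{\sigma<-\log q(x)\}$, we see that
\begin{equation}\label{kernel}
|k_q(x)-L|\le C(1+|\log|x||),\qquad\lim_{L\to\infty}(k_q(x)-L)=-\log q(x)-\gamma,
\end{equation}
for $x\ne0$, where $\gamma$ is Euler's constant. Since $dq$ is rotation invariant, $\int\log q(x)\,dq=2\log|x|+\textrm{const}$. Hence, if we put
$$J(\eta)=-\iiint\big(\log q(x-y)+\gamma\big)\eta(x)\eta(y)\,dx\,dy\,dq,$$
then $\cF(\eta)=\int\eta(\log\eta+V)-\frac\beta4J(\eta)$ up to a constant independent of $\eta$. We also have $\nabla k_q=-(e^{-\delta q}-e^{-q/\delta^2})\nabla\log q$, and so
\begin{equation}\label{gradK}
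|\nabla K|\le\frac C{|x|},\qquad\Big|\frac12\nabla K+\frac{x}{|x|^2}\Big|\le\frac{C}{|x|}\Big(\min(1,\delta|x|^2)+e^{-|x|^2/(2\delta^2)}\Big).
\end{equation}

We now define the random graph. Put $\zeta=\int\rho\,e^{-\delta|x|^2}$, which tends to $1$ as $L\to\infty$. Let $X_1,\ldots,X_N$ be independent with density $\tilde\rho=\zeta^{-1}\rho\,e^{-\delta|x|^2}$. Given $X$, take independently for each pair $i<j$ a Poisson process on $\cQ$ with intensity
$$\frac{\beta\zeta}{2N}\,k_q(X_i-X_j)\,dq,$$
and for each of its points $q$ insert an edge from $i$ to $j$ with label $q$. Call the resulting graph $G$, and write $\E$ for the expectation.

The $x$-marginal of $\nu_G$ has density
\begin{equation}\label{pG}
p_G(x)=\frac{1}{Z(G)}\prod_ie^{-V(x_i)-\delta|x_i|^2}\prod_\al\frac{k_{q_\al}(\Delta_\al x)}L,
\end{equation}
which defines $Z(G)$. For $\eta\in\cA$ with compact support, let $\mu_G^\eta$ be the law of the pair $(Y,\sigma)$ obtained as follows. The points $Y_1,\ldots,Y_N$ are independent with density $\eta$, and independent of $(X,G)$. Given $Y$, the $\sigma_\al\in I$ are independent, with densities $\exp(-e^{\sigma_\al}q_\al(\Delta_\al Y))/k_{q_\al}(\Delta_\al Y)$. Note that this is also the conditional law of $\sigma$ given $x$ under $\nu_G$.

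\begin{proposition}\label{entropy}
For every $\eta\in\cA$ with compact support,
$$\Lim\frac1N\,\E\,H(\mu_G^\eta|\nu_G)\le\cF(\eta)-\cF(\rho).$$
In particular, $\rho$ minimizes $\cF$ on $\cA$.
\end{proposition}

The proof rests on the observation that the conditional law of $X$ given $G$ is close to $p_G$. By Bayes' rule, the density $p(\cdot|G)$ of this law is proportional to $fp_G$, where
$$\log f(x)=\beta\sum_i\Phi_\rho(x_i)-\frac{\beta\zeta}{2N}\sum_{i<j}K(x_i-x_j).$$
Here we have used (\ref{mf}), and the second sum comes from the exponential factors in the Poisson probabilities. Let $\mu_G$ be the probability measure proportional to $f\nu_G$.

\begin{lemma}\label{planted}
We have $\Lim\frac1N\,\E\,H(\mu_G|\nu_G)=0$.
\end{lemma}
\begin{proof}
The function $f$ is $C^1$ and $\nabla\log f$ is bounded, since $\rho$ is bounded and $n\ge2$. Compute
$$\nabla_{x_1}\log f(X)=R(X_1)-\frac{\beta\zeta}2\Big(\frac1N\sum_{j\ge2}\nabla K(X_1-X_j)-(\nabla K*\tilde\rho)(X_1)\Big),$$
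where
$$R(x)=-\beta\int\Big(\frac{x-y}{|x-y|^2}+\frac12\nabla K(x-y)\Big)\rho(y)\,dy+\frac\beta2\int\nabla K(x-y)\big(1-e^{-\delta|y|^2}\big)\rho(y)\,dy.$$
By independence, the term in parentheses in the first formula has mean square at most $C_L/N$.

To estimate $R$ we use (\ref{gradK}) and $1-e^{-\delta|y|^2}\le2\min(1,\delta|x-y|^2)+2\min(1,\delta|x|^2)$. This gives
$$|R(x)|\le C\int\Big(\min(1,\delta|x-y|^2)+\min(1,\delta|x|^2)+e^{-|x-y|^2/(2\delta^2)}\Big)\frac{\rho(y)}{|x-y|}\,dy.$$
The last term contributes at most $C\delta^{n-1}\le C\delta$. For the first two we use $\min(1,\delta r^2)\le(\delta r^2)^{(1+\ve)/2}$ and (\ref{moment}). The result is
$$|R(x)|\le C\delta^{(1+\ve)/2}\jp{x}^\ve.$$
Using (\ref{moment}) again,
$$\E\int|\nabla\log f|^2d\mu_G=\E|\nabla\log f(X)|^2\le CN\delta^{1+\ve}+C_L.$$
Lemma \ref{lsi} now gives
$$\limsup_{N\to\infty}\frac1N\,\E\,H(\mu_G|\nu_G)\le CL^3e^{-\ve L}+\frac{3n}L,$$
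and we let $L\to\infty$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{entropy}]
We first bound $Z(G)$ from above. From (\ref{pG}),
$$\log Z(G)=\log\frac{p(X|G)}{p_G(X)}-\log\frac{p(X|G)}{\prod_i\tilde\rho(X_i)}-\sum_i\big(\log\rho+V-\log\zeta\big)(X_i)+\sum_\al\log\frac{k_{q_\al}(\Delta_\al X)}{L}.$$
The first term on the right has expectation $\E H(\mu_G|\nu_G)$. The logarithm in the second term has nonnegative expectation, being an average of relative entropies. The expectation of the last sum is
$$\frac{(N-1)\beta\zeta}{4}\iiint\Big(k_q\log\frac{k_q}L\Big)(x-y)\,\tilde\rho(x)\tilde\rho(y)\,dx\,dy\,dq.$$
Now $k\log(k/L)\le(k-L)+(k-L)^2/L$, and $(1+|\log|x-y||)^2\rho(x)\rho(y)$ is integrable by Lemma \ref{decay}. So (\ref{kernel}), dominated convergence and Lemma \ref{planted} give
\begin{equation}\label{upper}
\Lim\frac1N\,\E\log Z(G)\le-\int\rho(\log\rho+V)+\frac\beta4J(\rho).
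\end{equation}

Next, $\mu^\eta_G$ and $\nu_G$ have the same conditional law of $\sigma$ given $x$. Therefore
\begin{equation}\label{trial}
H(\mu_G^\eta|\nu_G)=\log Z(G)+N\int\eta\big(\log\eta+V+\delta|x|^2\big)-\sum_\al\iint\log\frac{k_{q_\al}(x-y)}L\,\eta(x)\eta(y)\,dx\,dy.
\end{equation}
The expectation of the last sum is
$$\frac{(N-1)\beta\zeta}4\int_{\cQ}\Big(\iint\frac{k_q(x-y)}{L}\,\tilde\rho(x)\tilde\rho(y)\,dx\,dy\Big)\Big(\iint L\log\frac{k_q(x-y)}L\,\eta(x)\eta(y)\,dx\,dy\Big)dq.$$
By (\ref{kernel}), the first factor tends to $1$ uniformly in $q$ as $L\to\infty$. In the second, $k_q\ge L/2$ for large $L$ because $\eta$ has compact support, and so $|L\log(k_q/L)|\le2|k_q-L|$. By dominated convergence the integral over $\cQ$ tends to $J(\eta)$. Combining this with (\ref{upper}) and (\ref{trial}) proves the stated inequality.

Since relative entropy is nonnegative, $\cF(\eta)\ge\cF(\rho)$. This extends to all $\eta\in\cA$ by truncation.
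\end{proof}

\section{Proof of Theorem \ref{mainthm}}\label{section5}

By Proposition \ref{exist}, a solution exists when $2\ell<\beta<2n$. Conversely, suppose that $\rho$ is a solution, so that it minimizes $\cF$ by Proposition \ref{entropy}. Let $\lambda>1$. Replacing $\rho$ by $\lambda^n\rho(\lambda x)$ strictly decreases $\int V\rho$ and changes the rest of $\cF$ by $(n-\beta/2)\log\lambda$. Hence $\beta<2n$. If $\ell\ge1$, replacing $\rho$ by $\lambda^{-\ell}\rho(x',x''/\lambda)$ changes $\cF$ by strictly less than $(\beta/2-\ell)\log\lambda$. Hence $\beta>2\ell$.

It remains to prove uniqueness. We keep the solution $\rho$, and the random graph built from it, fixed. A \emph{minimizer} will mean a minimizer of $\cF$ on $\cA$.

\begin{lemma}\label{even}
There is an even minimizer $\rho_0$ which is positive almost everywhere.
\end{lemma}
\begin{proof}
In case (A) we show that $\rho$ itself is even. Let $\phi$ be a bounded odd function with Lipschitz constant $1$, and let $F=\sum\phi(x_i)$. Each $\nu_\sigma$ is even, so (\ref{be}) with $\kappa=a$ gives $\log\int e^{tF}d\nu_G\le t^2N/(4a)$. By (\ref{dv}) and Proposition \ref{entropy},
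$$t\int\phi\,\eta\le\cF(\eta)-\cF(\rho)+\frac{t^2}{4a}$$
for all $t\in\R$ and all compactly supported $\eta\in\cA$. Applying this to the truncations of $\rho$ and then letting $t\to0$ from both sides, we get $\int\phi\rho=0$.

In case (B), let $\rho_0$ be obtained from $\rho$ by Steiner symmetrization in each coordinate direction in turn. This preserves positivity, the supremum and $\int\rho\log\rho$. It does not increase $\int V\rho$ or $\int\rho\log\jp{x}$. It also does not increase the interaction, as we see by applying the Riesz rearrangement inequality \cite[Chapter 3]{LL} along lines to the kernel $\log^+(r/|x-y|)$ and letting $r\to\infty$.
\end{proof}

Call $\psi$ a \emph{test function} if it is Lipschitz on $\R\times\cQ$, supported in $[0,1]\times\cQ$, and $0\le\psi<1$. For such $\psi$ define
$$g_\psi(x)=\iint\psi(\sigma,q)\exp(-e^\sigma q(x))\,d\sigma\,dq,\qquad\mathcal{S}_\psi(\eta)=\int\exp\Big(-\frac\beta2\,g_\psi*\eta\Big)\eta.$$

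\begin{lemma}\label{stat}
For each test function $\psi$, all minimizers have the same value of $\mathcal{S}_\psi$.
\end{lemma}
\begin{proof}
We will apply Lemma \ref{stab} with $\chi=-\log(1-\psi)$. Let $\eta\in\cA$ have compact support, with $\eta\le B$. We claim that
\begin{equation}\label{limits}
\Lim\Big|\frac1N\,\E\int S\,d\mu_G^\eta-\mathcal{S}_\psi(\eta)\Big|=0,\qquad\Lim\frac1N\,\E\int T\,d\mu_G^\eta\le C\big(\kappa+\kappa^{-1}M^{-1/2}\big),
\end{equation}
where $C$ depends only on $n$, $\beta$ and $B$.

By symmetry it suffices to consider the vertex $1$. Given $X$ and $Y$, the pairs $(\sigma_\al,q_\al)$ for the edges at this vertex form a Poisson process on $I\times\cQ$ with intensity
$$\Lambda(\sigma,q)=\frac{\beta\zeta}{2N}\sum_{j\ge2}r_j(q)\exp\big(-e^\sigma q(Y_1-Y_j)\big),\qquad r_j(q)=\frac{k_q(X_1-X_j)}{k_q(Y_1-Y_j)}.$$
For large $L$ we have $r_j\le6$, and (\ref{kernel}) shows that $\E|r_j(q)-1|\to0$ as $L\to\infty$, uniformly in $q$. The formula for the Laplace functional of a Poisson process gives
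$$\frac1N\,\E\int S\,d\mu^\eta_G=\E\exp\Big(-\iint\psi\Lambda\,d\sigma\,dq\Big).$$
The first part of (\ref{limits}) now follows from the law of large numbers.

Given $X$ and $Y$, the number $n_1$ is Poisson with mean at most $\frac{3\beta}N\sum_{j\ge2}h(Y_1-Y_j)$, where $h(y)=\int_0^\infty\exp(-e^\sigma|y|^2/2)\,d\sigma$. Since $h\in L^1\cap L^2$ and $\eta\le B$, we get $\E n_1^2\le C$. Finally, if $D_1>M$ then $\sum_{\al\ni1}(e^{\sigma_\al}/M)^{1/2}\ge1$. The probability of this is at most
$$M^{-1/2}\iint e^{\sigma/2}\,\E\Lambda\,d\sigma\,dq\le CM^{-1/2}\int_{\R}e^{\sigma/2}\min(1,e^{-n\sigma/2})\,d\sigma\le CM^{-1/2}.$$
This proves (\ref{limits}).

Now let $\eta_0,\eta_1\in\cA$ be compactly supported and bounded by $B$. For each $G$, apply Lemma \ref{stab} to the $\sigma$-marginals of $\mu_G^{\eta_0}$ and $\mu_G^{\eta_1}$. Taking expectations and using (\ref{limits}) and Proposition \ref{entropy}, we obtain
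$$|\mathcal{S}_\psi(\eta_0)-\mathcal{S}_\psi(\eta_1)|\le C\Big(\kappa+\kappa^{-1}M^{-1/2}+\frac{M^2}\kappa\big(\cF(\eta_0)+\cF(\eta_1)-2\cF(\rho)\big)\Big),$$
with $C$ independent of $\kappa$, $M$ and the supports. Take $\eta_0,\eta_1$ to be the truncations at radius $r$ of two minimizers, and let first $r\to\infty$, then $M\to\infty$, and then $\kappa\to0$.
\end{proof}

We can now show that every minimizer $\rho_1$ is a translate of $\rho_0$. Choose nonzero test functions $\psi_1,\psi_2,\ldots$ whose span is dense in $L^1([0,1]\times\cQ)$. For $j=0,1$ let $W_j$ be a random point with density $\rho_j$. Applying Lemma \ref{stat} to $\sum_{k\le p}t_k\psi_k$ for small $t_k\ge0$, we see that the two bounded random vectors
$$\big((g_{\psi_k}*\rho_j)(W_j)\big)_{k\le p},\qquad j=0,1,$$
have the same Laplace transform on an open set, and so have the same law. We draw two conclusions from this.

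First, their means agree. Hence $\iint e^{-q(x-y)}\rho_j(x)\rho_j(y)\,dx\,dy$ is independent of $j$ for $q\in\cQ$, and then for all positive definite $q$ by analyticity. Taking $q=t|x|^2$, multiplying by $t^{n/2}$ and letting $t\to\infty$ gives
\begin{equation}\label{L2}
\|\rho_0\|_{L^2}=\|\rho_1\|_{L^2}.
\end{equation}

Second, their supports agree. Since $0$ lies in the support of $\rho_0$, there are points $y_p\in\R^n$ with
$$|(g_{\psi_k}*\rho_1)(y_p)-(g_{\psi_k}*\rho_0)(0)|\le1/p,\qquad k=1,\ldots,p.$$
The $y_p$ are bounded, because $(g_{\psi_1}*\rho_0)(0)>0$ while $g_{\psi_1}*\rho_1$ vanishes at infinity. If $y$ is a limit point, then
$$\int e^{-q(x)}\rho_0(x)\,dx=\int e^{-q(x)}\rho_1(y+x)\,dx$$
for $q\in\cQ$, and again for all positive definite $q$. By the Stone-Weierstrass theorem, the functions $e^{-q}$ span a dense subspace of the even continuous functions vanishing at infinity. As $\rho_0$ is even, it follows that
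$$\rho_0(x)=\frac12\big(\rho_1(y+x)+\rho_1(y-x)\big).$$
By (\ref{L2}) and the parallelogram law, the two terms on the right are equal. Thus $\rho_1$ is a translate of $\rho_0$.

Every solution is a minimizer by Proposition \ref{entropy}, so every solution has the form $\rho(\cdot-y)$. Translating $\rho$ translates $\Phi_\rho$, up to an additive constant. Hence $\rho(\cdot-y)$ solves (\ref{mf}) if and only if $V(x)-V(x-y)$ is constant. Comparing $x=0$ with $x=y$, we see that this happens exactly when $V(y)=0$. In particular the solution $\rho(-x)$ equals $\rho(x-y)$ for some $y\in\{V=0\}$, and then $\rho(x-y/2)$ is an even solution. No other translate is even, since an integrable positive function cannot be periodic. This finishes the proof of Theorem \ref{mainthm}. \qed

\end{document}
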